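\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}\def\Z{{\bf Z}}\def\Q{{\bf Q}}\def\N{{\bf N}}
\def\K{{\bf K}}\def\F{{\bf F}}
\def\Lm{\Lambda}\def\Om{\Omega}\def\ga{\gamma}\def\lm{\lambda}
\def\ep{\epsilon}\def\ka{\kappa}
\def\cA{{\cal A}}\def\cB{{\cal B}}\def\cP{{\cal P}}\def\cT{{\cal T}}
\def\cH{{\cal H}}\def\cU{{\cal U}}
\def\sg{\operatorname{sg}}\def\rank{\operatorname{rank}}
\def\coker{\operatorname{coker}}\def\ev{{\rm ev}}
\def\hb{\hfill$\blacksquare$\medskip}

\title{Infinitely many closed geodesics on compact\\ simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We show that a reversible Finsler metric, and in particular a Riemannian metric,
on a compact manifold of dimension at least $2$ with finite fundamental group has
infinitely many geometrically distinct closed geodesics. No non-degeneracy, curvature
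or cohomological condition is imposed.}
\end{abstract}

{\bf Key words}: Closed geodesics, reversible Finsler metrics, free loop spaces,
Smith theory.

{\bf Mathematics Subject Classification}: 53C22, 58E05, 58E10, 55N91.

\section{Introduction and main results}

How many closed geodesics must a compact manifold carry? One always exists, by the
work of Birkhoff \cite{Bir} for spheres and of Lyusternik and Fet \cite{LyF} in
general. On the $2$-sphere there are infinitely many. This is due to Bangert
\cite{Ban} and Franks \cite{Fra} for Riemannian metrics, and to De Philippis, Marini,
Mazzucchelli and Suhr \cite{DMMS} for Finsler metrics which are {\it reversible},
i.e., satisfy $F(-v)=F(v)$. Without reversibility the number can be finite, as
Katok's metrics on spheres show \cite{Kat}.

The $m$-th iterate of a closed geodesic $c:S^1=\R/\Z\to M$ is $c^m(t)=c(mt)$, and $c$
is {\it prime} if it is not a higher iterate. For a reversible metric, prime closed
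geodesics are {\it geometrically distinct} if they lie on different orbits of the
group $O(2)$ of rotations and reflections of $S^1$. Let ${\rm CG}(M,F)$ be the set of
these orbits. The classical conjecture in the subject is that
\begin{equation}\label{conj}
 {}^{\#}{\rm CG}(M,g)=+\infty
\end{equation}
for all compact Riemannian manifolds $(M,g)$ of dimension at least $2$. For simply
connected manifolds, two well-known theorems reduce it to a special class.

\smallskip
{\bf Theorem A.} (Gromoll and Meyer \cite{GrM}; Matthias \cite{Mat} for Finsler
metrics) {\it If a compact simply connected Finsler manifold has finitely many prime
closed geodesics, the rational Betti numbers of its free loop space are bounded.}

\smallskip
{\bf Theorem B.} (Vigu\'e-Poirrier and Sullivan \cite{ViS}) {\it For a compact simply
connected manifold $M$ of positive dimension, infinitely many of these Betti numbers
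are non-zero. They are bounded if and only if}
\begin{equation}\label{mono}
 H^*(M;\Q)\cong\Q[x]/(x^{h+1}),\qquad \deg x=d\ge2,\quad h\ge1 .
\end{equation}

In the class \eqref{mono}, the conjecture holds for generic metrics by Rademacher
\cite{Rad3}. For arbitrary metrics, Duan and Long gave the following lower bound,
together with its analogue for irreversible metrics.

\smallskip
{\bf Theorem C.} (Theorem 1.2 of \cite{DuL}) {\it If $F$ is a reversible Finsler
metric on a compact simply connected manifold $M$ with $\dim M\ge2$, then
${}^{\#}{\rm CG}(M,F)\ge2$.}

\smallskip
Two recent preprints obtain \eqref{conj} on the model manifolds of the class
\eqref{mono}.

\smallskip
{\bf Theorem D.} (OpenAI \cite{OAI} for spheres; Chen, Deng and Zhang \cite{CDZ})
{\it The equality \eqref{conj} holds for all Riemannian metrics on a manifold
diffeomorphic to a simply connected compact rank one symmetric space.}

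\smallskip
The class \eqref{mono} is much larger than this list. It contains exotic spheres,
fake projective spaces, and rational homology spheres and projective spaces with
torsion. (For manifolds with torsion, a preprint of Ndombol \cite{Ndo} studies the
growth of the mod $p$ Betti numbers of the loop space.) Here we replace the bound $2$
in Theorem C by $+\infty$ under the same hypotheses.

\smallskip
{\bf Theorem 1.1.} {\it Let $M$ be a compact simply connected manifold with
$\dim M\ge2$. Then each reversible Finsler metric on $M$, and so each Riemannian
metric, has infinitely many geometrically distinct closed geodesics.}

\smallskip
{\bf Theorem 1.2.} {\it The same is true for every compact connected manifold of
dimension at least $2$ with finite fundamental group.}

\smallskip
In dimension $2$ we quote \cite{DMMS}. In higher dimensions we give a full proof,
which uses no result of \cite{DuL}, \cite{OAI}, \cite{CDZ} or \cite{Ndo}. By Katok's
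examples reversibility cannot be dropped, and we claim nothing new about irreversible
metrics.

We outline the argument for $\dim M\ge4$. Suppose that ${\rm CG}(M,F)$ is finite, so
that \eqref{mono} holds. Let $\Lm$ be the free loop space and $\Lm^a$ the set of
loops of length less than $a$. We use coefficients in $\F_p$ for a {\it large odd}
prime $p$, at which the torsion of $M$ is invisible.

(i) The dimension of the cokernel of $H^*(\Lm)\to H^*(\Lm^a)$ is bounded
independently of $a$.

(ii) Let $T(a)$ be the dimension of the part of this cokernel in degrees
$\equiv d-1$ mod $2$. Smith theory gives $T(pa)\ge T(a)$, and equality forces
$H^*_{S^1}(\Lm^{pa})$ to be torsion free over $H^*(BS^1)$ in degrees $\equiv d$
mod $2$. By (i), equality holds on arbitrarily long intervals.

(iii) Write $\sg$ for the difference of the dimensions of the $+1$ and $-1$
eigenspaces of loop reversal. Reversal exchanges the critical circles in pairs. On
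the intervals from (ii), and away from the lengths of $p$-fold iterates, this implies
that
\begin{equation}\label{psi}
 \psi_j(a)=\sg H^j(\Lm^a)-\sg H^{j-1}(\Lm^a),\qquad j\equiv d-1\pmod2,
\end{equation}
does not depend on $a$.

(iv) For a suitable $j$, however, $\psi_j(a)$ changes within a bounded range of
lengths from $0$ to the corresponding number for $\Lm$, which is not $0$.

Several ideas here come from earlier work. Playing a Smith inequality against a
uniform bound in filtered homology goes back to Shelukhin \cite{She}, and was used
for Reeb flows by \c Cineli, Ginzburg and G\"urel \cite{CGG}. Its use for closed
geodesics is due to \cite{OAI}. That paper counts the classes of a sublevel set which
do not extend to $\Lm$, bounds this count by means of a uniform filling theorem, and
rescales an interval on which it is maximal. Our Section 3 adapts the based loop
version of the filling argument in \cite{CDZ}, with its square of cuts and its
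Mayer--Vietoris step, to Finsler metrics and arbitrary fields. Behind both versions
stand the product of Goresky and Hingston \cite{GoH} and the resonance theorem of
Hingston and Rademacher \cite{HiR}; see also \cite{COS}.

The papers \cite{OAI} and \cite{CDZ} work at the prime $2$ and rely on equivariant
computations for the symmetric metric. The new points of the present paper are the
inequality in a single parity in (ii) and the conservation law in (iii). They need
only rational information on $M$. Step (iv) fails for $S^3$, and there we follow the
mod $2$ argument of \cite{OAI}, in a form shortened by the group structure of $S^3$.

Section 2 collects the Morse theory and the cohomology of loop spaces that we need.
Sections 3 and 4 establish (i), and Section 5 establishes (ii) and (iii). Section 6
prepares the case of $S^3$. The two theorems are proved in Section 7.

Manifolds are connected and have no boundary. We write $\N$ for the positive integers
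and $[a]$ for the integer part of $a$. Homology is singular, with coefficients in a
field $\K$ unless stated otherwise, and $H^*_G$ is Borel cohomology. For a graded
space $V$, the sum of the $V^j$ with $j\equiv i$ mod $2$ is denoted by $V^{[i]}$.

\section{Critical point theory and the topology of loop spaces}

In Sections 2--6, $(M,F)$ is a compact simply connected reversible Finsler manifold
of dimension $n\ge3$.

\subsection{Sublevel sets and critical groups}

Let $\Lm$ be the space of $H^1$ loops in $M$, and $P(x,y)$ the space of $H^1$ paths
$[0,1]\to M$ from $x$ to $y$. We identify $M$ with the constant loops and put
$\ev(\ga)=\ga(0)$. Length and energy are $L(\ga)=\int F(\dot\ga)$ and
$E(\ga)=\int F(\dot\ga)^2$. For a space $Y$ of paths or loops and
$a\in[-\infty,\infty]$, set $Y^a=\{\ga\in Y\mid L(\ga)<a\}$. For $a>0$ set also
$X_a=\{\ga\in\Lm\mid E(\ga)<a^2\}\subset\Lm^a$. The group $G=O(2)$ acts on $\Lm$ and
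preserves $L$ and $E$. Put
\[
 (r\ga)(t)=\ga(-t),\quad(\tau\ga)(t)=\ga(t+\tfrac12),\quad
 R=\langle r\rangle,\quad\Gamma=\langle r,\tau\rangle ,
\]
and let $C_p\subset S^1$ be the subgroup of order $p$.

Fix $\delta\in(0,1]$ below the injectivity radius. If ${\rm dist}(x,y)\le\delta$, the
minimizing geodesic $[x,y]$ is unique and depends continuously on $(x,y)$.
Restrictions $\ga|_{[s,t]}$ are rescaled linearly to $[0,1]$, and the factors of a
concatenation $*$ get equal times. These operations are continuous in $H^1$, also at
$s=t$. Different bracketings of a concatenation are related by length preserving
homotopies and will not be distinguished.

\medskip
{\bf Lemma 2.1.} {\it Let $0<a<\infty$.

(i) The inclusion $X_a\subset\Lm^a$ is a weak homotopy equivalence.

(ii) Let $N=[a/\delta]+1$. Each compact family in $P(x,y)^a$ can be deformed within
$P(x,y)^a$ to geodesic polygons with $N$ equal time steps and edges shorter than
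$a/N$. These polygons form an open subset of $M^{N-1}$ and have compact closure in
$P(x,y)$.

(iii) For each of the groups $C_p$ and $\Gamma$, the space $X_a$ is equivariantly
homotopy equivalent to an open subset of a power of $M$, on which the group acts by
permuting the factors.}

\medskip
{\bf Proof.} Divide the parameter domain into $m$ equal intervals, on each of which
the curves under consideration have length less than $\delta$. Replace the curve on a
growing central subinterval of each interval by the minimizing geodesic. This
straightening increases neither $L$ nor $E$. It applies to all of $X_a$ if
$m>a^2/\delta^2$, and it is equivariant if $2p$ divides $m$. This proves (iii).

Given a compact family of curves of length less than $a$, straighten it to polygons
with edge lengths $l_1,\dots,l_m$. Then move the times $t_i$ spent on the edges
linearly from $1/m$ to $(l_i+\ep)/(L+m\ep)$. For small $\ep>0$ the final curves have
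speed less than $a$. The energy $\sum l_i^2/t_i$ is convex in $(t_i)$, so loops
starting in $X_a$ stay there. This proves (i). Straightening once more, with $N$
intervals, gives (ii). \hb

By (i), $X_a$ and $\Lm^a$ have the same Borel cohomology for every closed subgroup of
$G$. We shall derive a contradiction from the assumption

\smallskip
{\bf (F)} {\it ${\rm CG}(M,F)$ is finite, with representatives $c_1,\dots,c_q$.}

\smallskip\noindent
Under (F), put $\ell_i=L(c_i)$ and $\Sigma=\{m\ell_i\mid m\in\N,\ 1\le i\le q\}$. Let
$\hat i(c_i)=\lim i(c_i^m)/m$ be the mean index, and call
$\alpha_i=\hat i(c_i)/\ell_i\ge0$ the {\it frequency} of $c_i$. The critical group of
a closed geodesic $c$ of length $t$ is $C_*(c)=H_*(X_t\cup S^1\cdot c,X_t)$. The next
lemma is standard.

\medskip
{\bf Lemma 2.2.} (cf. \cite{GrM}, \cite{Cha}, and for Finsler metrics \cite{Mer},
\cite{Mat}, \cite{Rad2}, \cite{BaL}) {\it Assume (F).

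(i) The inclusion $M\subset\Lm^a$ is a weak equivalence for small $a>0$. So is
$\Lm^a\subset\Lm^b$ if $0<a<b$ and $[a,b)\cap\Sigma=\emptyset$.

(ii) Let $t\in\Sigma$, let $K_t$ be the set of closed geodesics of length $t$, and let
$\ep>0$ be small. The inclusion $(X_t\cup K_t,X_t)\subset(\Lm^{t+\ep},\Lm^t)$ induces
an isomorphism in homology. Thus $H_*(\Lm^{t+\ep},\Lm^t)$ is the sum of the critical
groups of the circles in $K_t$.

(iii) The total dimensions of the groups $C_*(c_i^m)\cong C_*(rc_i^m)$ are bounded
independently of $m$, and $C_j(c_i^m)=0$ unless $|j-\alpha_im\ell_i|\le3n$.}

\medskip
Part (iii) is often stated over $\Q$, but it holds over any field. Indeed, a
neighborhood of a critical circle fibres over that circle. The critical group of a
fibre is that of the characteristic manifold, shifted by the index, and only finitely
many groups of characteristic manifolds occur among the iterates. The Wang sequence
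then bounds $\dim C_*(c_i^m)$. The range of degrees follows from the bound $2n-2$ on
the nullity and from $|i(c^m)-m\hat i(c)|\le n$ (see \cite{Bot}, \cite{Rad1}).

In particular $H^*(\Lm^a)$ is finite dimensional for $a<\infty$.

\medskip
{\bf Lemma 2.3.} {\it Assume (F), and let $t$ and $\ep$ be as above.

(i) If ${\rm char}\,\K\ne2$, then $\sg H^j_{S^1}(\Lm^{t+\ep},\Lm^t)=0$ for all $j$,
where $\sg$ refers to the involution induced by $r$.

(ii) Let $e\in H^n_R(\Lm)$ be the pull-back of a generator of $H^n(M)$ by the
$R$-invariant map $\ev$. Then $e$ annihilates $H^*_R(\Lm^{t+\ep},\Lm^t)$.}

\medskip
{\bf Proof.} No critical circle in $K_t$ is preserved by $r$, since
$c(s-\cdot)=c(\cdot)$ would give $\dot c(s/2)=0$. Hence $K_t=K'\sqcup rK'$ with $K'$
a union of circles. Choose an $S^1$-invariant open neighborhood $\cU$ of $K'$ such
that $\cU\cap r\cU=\emptyset$ and all loops in $\cU$ miss one fixed point of $M$. Put
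$Y=((X_t\cup K')\cap\cU,X_t\cap\cU)$. By Lemma 2.2 (ii) and excision, the $G$-map
$Y\sqcup rY\to(\Lm^{t+\ep},\Lm^t)$ induces isomorphisms in ordinary and hence in
Borel cohomology. In $H^j_{S^1}$ the involution exchanges the two summands, which
gives (i). The $R$-equivariant group is $H^*(Y)$, and $e$ vanishes on $\cU$, which
gives (ii). \hb

\subsection{The cohomology of the based and free loop spaces}

We consider fields $\K$ for which
\begin{equation}\label{monoK}
 H^*(M;\K)\cong\K[x]/(x^{h+1}),\quad\deg x=d\ge2,\quad
 h=1\text{ if $d$ is odd}.
\end{equation}
Then $n=dh$. Put $D=d(h+1)-2$ for even $d$, and $D=d-1$ for odd $d$.

\medskip
{\bf Lemma 2.4.} {\it Assume \eqref{monoK}, and let $\Om$ be the based loop space of
$M$. For $k\ge0$ the group $H^{kD}(\Om)$ is one dimensional; let $z_k$ be a
generator. For $k\ge1$ we have $H^j(\Om)=0$ if $kD-n+1<j<kD$, while
$H^{kD-n+1}(\Om)$ is one dimensional and is generated by a cup multiple of
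$z_{k-1}$.}

\medskip
{\bf Proof.} We use the Eilenberg--Moore spectral sequence of algebras \cite{McC},
with $E_2={\rm Tor}_{H^*(M)}(\K,\K)$. For odd $d$ this has one generator in each of
the even degrees $kD$, and $D=n-1$, so the lemma follows.

For even $d$, $E_2$ is the product of an exterior algebra on a class $\sigma$ and a
divided power algebra. It has the basis $z_k$, $\sigma z_k$, in total degrees $kD$,
$kD+d-1$ and homological degrees $2k$, $2k+1$. A differential raises the total degree
and lowers the homological degree, so all differentials vanish. Finally
$kD-n+1=(k-1)D+d-1$. \hb

{\bf Lemma 2.5.} {\it Assume \eqref{mono} and $n\ge4$. For all sufficiently large
primes $p$, the field $\K=\F_p$ satisfies \eqref{monoK} and has the following
properties.

(i) The map $H^j_{S^1}(\Lm)\to H^j(\Lm)$ is onto for $j\equiv d-1$ mod $2$.

(ii) There is $j_0\equiv d-1$ mod $2$ such that $\sg H^j(\Lm)\ne\sg H^{j-1}(\Lm)$
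for all $j\in j_0+D\N$.}

\medskip
{\bf Proof.} We begin over $\Q$. Let $\Delta$ be the operator of degree $-1$ on
$H^*(\Lm)$ defined by the circle action. It anticommutes with $r^*$. In the Sullivan
model of $\Lm$ it is induced by the derivation which sends each generator $v$ of the
model of $M$ to $\bar v$, and $\bar v$ to $0$ (\cite{ViS}, \cite{ViB}).

For odd $d$, $H^*(\Lm;\Q)$ has the basis $\bar x^k$, $x\bar x^k$ with $k\ge0$, where
$\deg\bar x=d-1$, and $\Delta(x\bar x^k)=\bar x^{k+1}$. For even $d$, the model has
generators $x,y,\bar x,\bar y$ with $\deg\bar y=D$, and its differential is given by
$y\mapsto x^{h+1}$ and $\bar y\mapsto-(h+1)x^h\bar x$. The reduced cohomology has the
basis
\[
 a_{i,k}=x^i\bar y^k+k(h+1)x^{i-1}y\bar x\bar y^{k-1},\qquad
 b_{i,k}=x^{i-1}\bar x\bar y^k\qquad(1\le i\le h,\ k\ge0),
\]
in degrees $kD+id$ and $kD+id-1$, and $\Delta a_{i,k}=(i+k(h+1))b_{i,k}$. In both
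cases $\Delta$ is injective on the reduced cohomology in degrees $\equiv d$ mod $2$.

Clearly \eqref{monoK} holds for $\F_p$ if $p$ is large. Suppose also that $p>h+1$.
The Eilenberg--Moore spectral sequence converging to $H^*(\Lm;\F_p)$ starts from the
Hochschild homology of $A=H^*(M;\F_p)$. For odd $d$ this is the product of $A$ and a
divided power algebra on $\bar x$. For even $d$ it is the homology of the free
$A$-module on the symbols $\ga_k(\bar y)$ and $\bar x\ga_k(\bar y)$, with
differential $\ga_k(\bar y)\mapsto(h+1)x^h\bar x\ga_{k-1}(\bar y)$. In either case it
has the same Poincar\'e series as $H^*(\Lm;\Q)$. Hence $H^*(\Lm;\Z_{(p)})$ is torsion
free, and $H^*(\Lm;\F_p)$ is its reduction mod $p$.

(i) Work over $\Z_{(p)}$ and relative to a constant loop. In the Gysin sequence
\[
 \tilde H^{i-2}_{S^1}(\Lm)\to\tilde H^i_{S^1}(\Lm)\xrightarrow{\pi^*}
 \tilde H^i(\Lm)\xrightarrow{\pi_!}\tilde H^{i-1}_{S^1}(\Lm)
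\]
we have $\pi^*\pi_!=\pm\Delta$, so $\Delta\pi^*=0$. For $i\equiv d$ mod $2$, $\Delta$
is injective on the torsion free group $\tilde H^i(\Lm)$, and so $\pi^*=0$. By
induction $\tilde H^i_{S^1}(\Lm)=0$ for these $i$. Therefore $\pi^*$ is onto in the
other parity. Now reduce mod $p$.

(ii) Since $p$ is odd and there is no $p$-torsion, we may compute $\sg$ over $\Q$.
Let $k\ge1$. If $d$ is odd, then $d\ge5$, and we take $j=kD$. If $d\ge4$ is even, we
take $j=kD+d-1$. In these two cases $\dim H^j(\Lm)=1$ and $H^{j-1}(\Lm)=0$. If $d=2$,
then $h\ge2$, and we take $j=kD+3$. The groups $H^{j-1}(\Lm)$ and $H^j(\Lm)$ are then
spanned by $a_{1,k}$ and by $b_{2,k}=\bar xa_{1,k}$. Since $r^*x=x$ and
$\bar x=\Delta x$, we have $r^*\bar x=-\bar x$. So $r$ acts on these two lines by
opposite signs. \hb

\section{Cutting and joining paths}

In this section we assume \eqref{monoK}, but not (F).

We need cap products with supports. Let $Z\subset W\subset Y$, with $Z$ closed and
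$W$ open, and let $\ka\in H^m(Y,Y\setminus Z)$. Represent $\ka$ by a cocycle which
vanishes on simplices in $Y\setminus Z$. Homology can be computed with simplices
lying in $W$ or in $Y\setminus Z$. The cap product of the cocycle with such a simplex
is a multiple of one of its faces, and is zero unless the simplex lies in $W$. For
every pair $Y''\subset Y'$ of subspaces of $Y$ we thus get a map
\[
 \ka\cap\ :H_j(Y',Y'')\to H_{j-m}(Y'\cap W,Y''\cap W).
\]
It is natural under continuous maps and under enlarging $Z$ and $W$. It obeys the
usual rules for cross products, and
$(\ka\cup\phi)\cap\eta=\pm\phi\cap(\ka\cap\eta)$ for $\phi\in H^*(W)$.

Fix points $o,o'$ at distance $\delta$, let $g=[o,o']$, and put
\[
 \Om=P(o,o),\qquad\Om'=P(o',o'),\qquad\cA=P(o,o'),\qquad\cB=P(o',o).
\]
For each $c\ge4$ choose $c'\ge c$ such that $\cA^c$ lies in the path component of $g$
in $\cA^{c'}$. This is possible by Lemma 2.1 (ii), because these components are open
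and exhaust $\cA$ as $c'\to\infty$. The following lemma is a version of the square of
cuts of \cite{CDZ}.

\medskip
{\bf Lemma 3.1.} {\it Let $N=kD$ with $k\ge1$. Let $\xi\in H_N((\Om')^\lm)$ have
non-zero image in $H_N(\Om')$, and suppose that $H^{N-n+1}(\cB)$ restricts to zero on
$\cB^\mu$, where $\lm,\mu\in\R$. Let $c\ge\max(\lm-\mu,0)+4$. Let
$\eta\in H_j(\Om^b,\Om^a)$, where $a<b\le\infty$ and either
\[
 {\rm(a)}\ \ a\ge\mu,\qquad\text{or}\qquad
 {\rm(b)}\ \ a=-\infty,\ \ b\ge\mu-3,\ \ j\ge N .
\]
Then there is $\eta'\in H_{j-N}(\cA^{b-\mu+3},\cA^{a-\mu+3})$ such that}
\[
 \eta*g=\eta'*\xi\qquad\text{in }\ H_j(\cA^{b+c'},\cA^{a+c'}).
\]

{\bf Proof.} Put $I=[0,1]$ and $Y=\Om\times(\Om')^\lm\times I^2$. Define
$f:Y\to M\times M$ by $f(y,x,s,t)=(y(s),x(t))$. On the open set $V\subset Y$ where
${\rm dist}(y(s),x(t))<\delta$, exchange the tails of the two loops:
\[
 A=y|_{[0,s]}*[y(s),x(t)]*x|_{[t,1]}\in\cA,\qquad
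 B=x|_{[0,t]}*[x(t),y(s)]*y|_{[s,1]}\in\cB .
\]
Then
\begin{equation}\label{len}
 L(A)+L(B)<L(y)+L(x)+2 .
\end{equation}
No point of $V$ lies over a corner of $I^2$, since ${\rm dist}(o,o')=\delta$.

Let $\Theta$ be the Thom class of the diagonal in $M\times M$, and let
$\omega\in H^{N-n+1}(\cB,\cB^\mu)$ map to a generator of $H^{N-n+1}(\cB)$. Define
subsets of $V$ by
\[
 Z=\{y(s)=x(t),\ L(B)\ge\mu\},\qquad W=\{L(B)>\mu-1\},
\]
and put
\[
 \ka=f^*\Theta\cup B^*\omega\in H^{N+1}(V,V\setminus Z)=H^{N+1}(Y,Y\setminus Z).
\]
By \eqref{len}, $L(A)<L(y)+c$ on $W$. So each oriented edge $S$ of $I^2$, regarded as
a cycle relative to the corners, gives a class
\[
 \Phi_S=A_*\bigl(\ka\cap(\eta\times\xi\times[S])\bigr)\in H_j(\cA^{b+c},\cA^{a+c}).
\]
The four edges add up to a boundary, so the four classes $\Phi_S$ add up to zero. We
compute them in turn.

{\it The edge $t=1$.} Here $f$ and $A$ do not depend on $x$, and $L(A)<L(y)+1$ on all
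of $V$. We may therefore replace $W$ by $V$ and regard $\omega$ as an absolute class.
Over this edge $V$ is a product $V_1\times(\Om')^\lm$, and capping with $f^*\Theta$
gives a class of the form $\eta_1\times\xi$. The projection of
$B^*\omega\cap(\eta_1\times\xi)$ to $V_1$ is $\pm(B^*\omega/\xi)\cap\eta_1$. The
slant product $B^*\omega/\xi$ has degree $1-n<0$ and vanishes. Since $A$ factors
through $V_1$, we get $\Phi_S=0$.

{\it The edge $s=0$.} Here $f$ and $A$ do not depend on $y$, and $L(A)<\lm+1$ on all
of $V$. In case (a) we have $\lm+1\le a+c$, so $\Phi_S=0$. In case (b) we have
$\lm+1\le b+c$, and the preceding argument applies with $\eta$ and $\xi$ exchanged,
because $j>N-n+1$. Again $\Phi_S=0$.

{\it The edge $t=0$.} Here $f$ and $B$, and hence $\ka$ and $W$, do not depend on
$x$. We have $A=A'(y,s)*x$, and $L(A')<L(y)-\mu+3$ on $W$ by \eqref{len}. Hence
$\Phi_S=\eta''*\xi$ for some $\eta''\in H_{j-N}(\cA^{b-\mu+3},\cA^{a-\mu+3})$.

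{\it The edge $s=1$.} Here $\ka$ and $W$ are pulled back from a class $\ka'$ and an
open set $W'$ in $(\Om')^\lm\times I$. We have $A=y*A''(x,t)$, and
$A''(W')\subset\cA^c$ by \eqref{len}. The class $\ka'\cap(\xi\times[I])$ lies in
$H_0(W')$. By the choice of $c'$, the image of $\Phi_S$ in
$H_j(\cA^{b+c'},\cA^{a+c'})$ is therefore
\[
 \pm\langle\ka',\xi\times[I]\rangle\ \eta*g .
\]

It remains to show that this coefficient is not zero. Let $\cP$ be the contractible
space of paths starting at $o'$, and $\cP_0$ the subspace of those not ending at $o$.
Over the $\delta$-ball about $o$, the end point fibration is trivialized up to fibre
homotopy by appending short geodesics. This gives a Thom isomorphism
$H^{N+1}(\cP,\cP_0)\cong H^{N-n+1}(\cB)\cong\K$. Regarded as a class relative to
$(\Om')^\lm\times\partial I$, the class $\ka'$ is the pull-back of a generator by
$(x,t)\mapsto x|_{[0,t]}$. This map sends $\xi\times[I]$ to an element of
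$H_{N+1}(\cP,\cP_0)\cong H_N(\cP_0)\cong\K$, and that element is, up to sign, the
image of $\xi$ under $\Om'\subset\cP_0$.

Consider the Serre spectral sequence of $\Om'\to\cP_0\to M\setminus\{o\}$. The base
has no homology above degree $n-d\le n-2$. By Lemma 2.4 the only non-zero term of
total degree $N$ is $H_N(\Om')\cong\K$. So $H_N(\Om')\to H_N(\cP_0)$ is onto, and
hence bijective. Thus the coefficient is non-zero, and a multiple $\eta'$ of $\eta''$
has the required property. \hb

{\bf Proposition 3.2.} {\it There are constants $\alpha,C_0\in(0,\infty)$ and a
function $J$, with $J(b)/b\to\alpha$ as $b\to\infty$, such that for large $b$}
\begin{align*}
 H_j(\Om^b)&\to H_j(\Om^{b+C_0})&&\text{is zero for }j\ge J(b),\\
 H_j(\Om,\Om^b)&\to H_j(\Om,\Om^{b+C_0})&&\text{is zero for }j<J(b).
\end{align*}

{\bf Proof.} Let $\lm_k$ be the infimum of the $\lm$ for which
$H_{kD}((\Om')^\lm)\to H_{kD}(\Om')$ is non-zero. Lemma 2.1 (ii) gives
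$kD\le n\lm_k/\delta$. Apply Lemma 3.1 (b) with $\mu=0$, $b=\infty$ and $j=(k+l)D$.
Since concatenation with $g$ is a homotopy equivalence, it shows that the Pontryagin
product $H_{lD}(\Om')\otimes H_{kD}(\Om')\to H_{(k+l)D}(\Om')$ is non-zero. Hence
$\lm_{k+l}\le\lm_k+\lm_l$. It follows that $\lm_k/k$ has a finite positive limit,
which we write as $D/\alpha$.

For $k\ge2$ put $\mu_k=\lm_{k-1}-1$. The class $z_{k-1}$ vanishes on
$(\Om')^{\lm_{k-1}}$. The homotopy equivalence $\cB\to\Om'$, $\ga\mapsto\ga*g$, maps
$\cB^{\mu_k}$ into this set. By Lemma 2.4, $H^{kD-n+1}(\cB)$ therefore restricts to
zero on $\cB^{\mu_k}$. So Lemma 3.1 applies with
\[
 \lm=\lm_k+1,\qquad\mu=\mu_k,\qquad c=\lm_1+6 .
\]
Note that $c$, and hence $c'$, does not depend on $k$.

Given a large $b$, let $k\ge2$ be minimal with $\mu_k\ge b+3$, and put $J(b)=kD$.
Then $\mu_k<b+3+\lm_1$ and $J(b)/b\to\alpha$. For $j\ge kD$, apply case (b) to
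$H_j(\Om^{\mu_k-3})$; there $\eta'=0$ because $\cA^0=\emptyset$. For $j<kD$, apply
case (a) to $H_j(\Om,\Om^{\mu_k})$; there $\eta'=0$ because its degree is negative.
In both cases $\eta*g=0$. Now append $g^{-1}$ and retract $g*g^{-1}$ along itself.
This proves the proposition with $C_0=c'+\lm_1+4$. \hb

{\bf Theorem 3.3.} {\it There is $C>0$ such that, for each $\theta>1$ and all
sufficiently large $a$,}
\begin{align}
 H_j(\Lm^a)&\to H_j(\Lm^{a+C})&&\text{is zero for }j\ge\theta\alpha a,\label{high}\\
 H_j(\Lm,\Lm^a)&\to H_j(\Lm,\Lm^{a+C})&&\text{is zero for }j\le\alpha a/\theta.
 \label{low}
\end{align}

{\bf Proof.} Call an open set $O\subset M$ admissible if the assertion holds, for
some $C$, with $\Lm_O=\ev^{-1}(O)$ in place of $\Lm$. Since $\theta>1$ is arbitrary,
bounded shifts of $a$ and $j$ do not affect the ranges of degrees.

Cover $M$ by finitely many open $\delta$-balls. Over each ball there is a continuous
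family of paths $\sigma_z\in P(o,z)$ of length at most $\rho={\rm diam}\,M+1$. For an
open subset $O$ of the ball, consider the maps
\[
 \Lm_O\to O\times\Om,\ \ \ga\mapsto(\ga(0),\sigma_{\ga(0)}*\ga*\sigma_{\ga(0)}^{-1}),
 \qquad O\times\Om\to\Lm_O,\ \ (z,y)\mapsto\sigma_z^{-1}*y*\sigma_z .
\]
Each adds at most $2\rho$ to the length. Their composite on $\Lm_O$ is homotopic to
the identity through maps which add at most $4\rho$. As $H_i(O)=0$ for $i>n$, the
K\"unneth formula and Proposition 3.2 show that $O$ is admissible, with constant
$C_0+4\rho$.

Suppose that $O_1$, $O_2$ and $O_1\cap O_2$ are admissible with constant $C$. Take an
absolute or relative class over $O_1\cup O_2$ in the corresponding range of degrees.
After the level is raised by $C$, its Mayer--Vietoris boundary vanishes, so it is a
sum of classes over $O_1$ and $O_2$. These vanish after the level is raised by $C$
again. Thus $O_1\cup O_2$ is admissible. Adding the balls one at a time, we find that
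$M$ is admissible. \hb

\section{Homology of sublevel sets with finitely many closed geodesics}

Under (F), the degrees near $\alpha a$, which Theorem 3.3 leaves open, are controlled
by the critical groups.

\medskip
{\bf Theorem 4.1.} {\it Assume (F) and \eqref{monoK}. Then $\alpha$ is one of the
frequencies $\alpha_i$, and the following hold for each $K>0$.

(i) For all sufficiently large $a$,
\[
 H^j(\Lm^a)=0\ \text{ if }\ 3n<j-\alpha a\le K,\qquad
 H^j(\Lm,\Lm^a)=0\ \text{ if }\ 3n<\alpha a-j\le K .
\]

(ii) As $a\to\infty$, the following sum stays bounded:
\[
 \sum_{j\ge\alpha a-K}\dim H^j(\Lm^a)+\sum_{j\le\alpha a+K}\dim H^j(\Lm,\Lm^a).
\]

(iii) The function $a\mapsto\dim\coker(H^*(\Lm)\to H^*(\Lm^a))$ is bounded on
$(0,\infty)$.}

\medskip
{\bf Proof.} We argue in homology. Choose $\theta>1$ so that
$[\alpha/\theta^3,\alpha\theta^3]$ contains no frequency different from $\alpha$, and
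let $a$ be large. By Lemma 2.2, the total dimension of $H_*(\Lm^{b+C},\Lm^b)$ is
bounded independently of $b>0$.

For $j\ge\theta\alpha a$, the group $H_j(\Lm^a)$ embeds in $H_j(\Lm^a,\Lm^{a-C})$ by
\eqref{high}. For $j\le\alpha a/\theta$, the group $H_j(\Lm,\Lm^a)$ is a quotient of
$H_j(\Lm^{a+C},\Lm^a)$ by \eqref{low}. So these degrees make a bounded contribution
to (ii).

Now let $\alpha a/\theta\le j\le\theta\alpha a$. Apply \eqref{high} at the level
$a'=a/\theta^2$ and \eqref{low} at the level $a''=\theta^2a$. We find that
$H_j(\Lm^a)$ embeds in $H_j(\Lm^a,\Lm^{a'})$, and that $H_j(\Lm,\Lm^a)$ is a quotient
of $H_j(\Lm^{a''+C},\Lm^a)$. An iterate of $c_i$ of length $t\in[a',a''+C]$
contributes to degree $j$ only if $|j/t-\alpha_i|\le3n/t$. For large $a$ the choice
of $\theta$ then forces $\alpha_i=\alpha$. Consequently
\[
 \dim H_j(\Lm^a)\le\sum_{L(c)<a}\dim C_j(c),\qquad
 \dim H_j(\Lm,\Lm^a)\le\sum_{L(c)\ge a}\dim C_j(c),
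\]
where $c$ runs over the loops $c_i^m$ and $rc_i^m$ with $\alpha_i=\alpha$ and
$|j-\alpha L(c)|\le3n$. Both sums are uniformly bounded. The first is empty if
$j>\alpha a+3n$, and the second is empty if $j<\alpha a-3n$. This proves (i)
and (ii).

If $\alpha$ were not a frequency, both sums would always be empty. Taking
$a=j/\alpha$ would give $H_j(\Lm)=0$ for all large $j$, contrary to Theorem B and the
universal coefficient theorem.

Finally, the cokernel in (iii) is in degree $j$ a quotient of $H^j(\Lm^a)$ and a
subspace of $H^{j+1}(\Lm,\Lm^a)$. So (iii) follows from (ii) and Lemma 2.2. \hb

\section{Smith theory at an odd prime}

In this section we assume (F) and $n\ge4$. We take $\K=\F_p$, where $p$ is an odd
prime as in Lemma 2.5.

Let $H$ be a finitely generated graded module over a polynomial ring $\K[u]$, and let
$t(H)$ be the number of cyclic summands of its torsion submodule. Then
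\begin{equation}\label{alg1}
 \dim H/uH=\rank H+t(H),\qquad\dim\ker(u:H\to H)=t(H).
\end{equation}
For a graded submodule $H'\subset H$ we have
\begin{equation}\label{alg2}
 \dim{\rm im}(H'\to H/uH)\le\rank H'+t(H).
\end{equation}
Indeed, the image of $H'$ in the free module $\bar H=H/{\rm torsion}$ is generated by
$\rank H'$ elements, and the kernel of $H/uH\to\bar H/u\bar H$ has dimension $t(H)$.

For $0<a\le\infty$ write $B_a=H^*(\Lm^a)$ and $\cH_a=H^*_{S^1}(\Lm^a)$. The latter is
a module over $H^*(BS^1)=\F_p[u]$, where $\deg u=2$. There is the Gysin sequence
\begin{equation}\label{gysin}
 \cdots\to\cH_a^{j-2}\xrightarrow{\ u\ }\cH_a^j\xrightarrow{\pi^*}B_a^j
 \xrightarrow{\pi_!}\cH_a^{j-1}\xrightarrow{\ u\ }\cH_a^{j+1}\to\cdots .
\end{equation}
It shows that $\cH_a$ is finitely generated for $a<\infty$. Since $r$ reverses the
orientation of $S^1$, it commutes with $\pi^*$ and anticommutes with $u$ and $\pi_!$.

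\medskip
{\bf Lemma 5.1.} {\it For $0<a\le\infty$ there are degree preserving
$\F_p[u]$-linear maps $\cH_{pa}\to B_a\otimes\F_p[u]$ which commute with restriction
to lower levels. For $a<\infty$ their kernels and cokernels are torsion modules.}

\medskip
{\bf Proof.} We have $H^*(BC_p)=\F_p[u]\oplus\vartheta\,\F_p[u]$ with
$\deg\vartheta=1$ and $\vartheta^2=0$. For an $S^1$-space $Y$, the Borel construction
for $C_p$ is a bundle over that for $S^1$, with fibre $S^1/C_p$, and $\vartheta$ is
non-zero on the fibre. By the Leray--Hirsch theorem,
\[
 H^*_{C_p}(Y)=H^*_{S^1}(Y)\oplus\vartheta H^*_{S^1}(Y),\qquad\text{so}\qquad
 H^*_{S^1}(Y)=H^*_{C_p}(Y)/\vartheta H^*_{C_p}(Y).
\]
The map $\ga\mapsto\ga^p$ identifies $\Lm^a$ with the fixed set of $C_p$ in
$\Lm^{pa}$. Restriction to it is a map
$H^*_{C_p}(\Lm^{pa})\to B_a\otimes H^*(BC_p)$. For $a<\infty$ this is an isomorphism
in large degrees, because Lemma 2.1 replaces $\Lm^{pa}$ by a finite dimensional
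manifold on which $C_p$ acts freely off the fixed set. Now reduce modulo
$\vartheta$. \hb

Let $I_a$ be the image of $B_\infty\to B_a$, and define
\[
 T(a)=\dim B_a^{[d-1]}-\dim I_a^{[d-1]} .
\]

{\bf Theorem 5.2.} {\it For $0<a<\infty$ there holds}
\[
 T(pa)\ge T(a)+t\bigl(\cH_{pa}^{[d]}\bigr).
\]

{\bf Proof.} Put $H=\cH_{pa}^{[d-1]}$. By Lemma 5.1, $\rank H=\dim B_a^{[d-1]}$. So
\eqref{gysin} and \eqref{alg1} give
\[
 \dim B_{pa}^{[d-1]}=\dim B_a^{[d-1]}+t(H)+t\bigl(\cH_{pa}^{[d]}\bigr).
\]
Let $H'\subset H$ be the image of $\cH_\infty^{[d-1]}$. The map of Lemma 5.1 sends
$H'$ into $I_a^{[d-1]}\otimes\F_p[u]$, so $\rank H'\le\dim I_a^{[d-1]}$. By
Lemma 2.5 (i), $I_{pa}^{[d-1]}$ is the image of $H'$ in $H/uH\subset B_{pa}$. Hence
\eqref{alg2} yields
\[
 \dim I_{pa}^{[d-1]}\le\dim I_a^{[d-1]}+t(H).
\]
The theorem follows by subtraction. \hb

{\bf Corollary 5.3.} {\it There are $0<s_0<s_1$ such that $\cH_a^{[d]}$ is torsion
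free whenever $a\in(p^ms_0,p^ms_1)$ for some $m\in\N$.}

\medskip
{\bf Proof.} The integer valued function $T$ is bounded by Theorem 4.1 (iii). By
Lemma 2.2 (i) it equals its maximum on some interval $(s_0,s_1)$. By Theorem 5.2 and
induction on $m$, it equals its maximum on each $(p^ms_0,p^ms_1)$, and the torsion
term vanishes there. \hb

We now use the pairing of the critical circles by $r$. Recall the numbers $\psi_j(a)$
from \eqref{psi}.

\medskip
{\bf Theorem 5.4.} {\it Let $[a_0,a_1]\subset(0,\infty)$ be disjoint from $p\Sigma$,
and suppose that $\cH_a^{[d]}$ is torsion free for all $a\in[a_0,a_1]$. Then
$\psi_j(a_0)=\psi_j(a_1)$ for every $j\equiv d-1$ mod $2$.}

\medskip
{\bf Proof.} For such $j$ put $\phi_j(a)=\sg\cH_a^j-\sg\cH_a^{j-1}$. As $p$ is odd,
$\sg$ is additive in exact sequences.

{\bf Step 1.} {\it $\phi_j$ is constant on $[a_0,a_1]$.}

It suffices to compare the levels $t\in\Sigma\cap[a_0,a_1)$ and $t'=t+\ep$. Since
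$t/p\notin\Sigma$, the map $B_{t'/p}\to B_{t/p}$ is an isomorphism. By Lemma 5.1 the
kernel of $\cH_{t'}\to\cH_t$ is then a torsion module. By hypothesis it is zero in
degrees $\equiv d$ mod $2$. With $C^*=H^*_{S^1}(\Lm^{t'},\Lm^t)$, the sequence of the
pair therefore breaks into $r$-equivariant exact sequences
\[
 0\to\cH_{t'}^{j-1}\to\cH_t^{j-1}\to C^j\to\cH_{t'}^j\to\cH_t^j\to C^{j+1}\to0 .
\]
By Lemma 2.3 (i), $\sg C^j=\sg C^{j+1}=0$. Hence $\phi_j(t')=\phi_j(t)$.

{\bf Step 2.} {\it $\psi_j=\phi_j+\phi_{j-2}$ on $[a_0,a_1]$.}

Multiplication by $u$ is injective on $\cH_a^{j-3}$ and on $\cH_a^{j-1}$. So
\eqref{gysin} gives the exact sequence
\[
 0\to\cH_a^{j-3}\to\cH_a^{j-1}\to B_a^{j-1}\to\cH_a^{j-2}\to\cH_a^j\to B_a^j\to0 .
\]
It is equivariant if the involutions on $\cH_a^{j-3}$ and $\cH_a^{j-2}$ are replaced
by their negatives. Therefore
\[
 \sg B_a^j-\sg B_a^{j-1}=\sg\cH_a^j-\sg\cH_a^{j-1}+\sg\cH_a^{j-2}-\sg\cH_a^{j-3},
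\]
as claimed. The two steps prove the theorem. \hb

\section{Smith theory at the prime two on the three-sphere}

In this section $M=S^3$ and $\K=\F_2$. The scheme of Lemma 6.2 and Theorem 6.3 is
that of \cite{OAI}.

We have $H^*(BG)=\F_2[w,U]$, where $w$ and $U$ are the Stiefel--Whitney classes of
the standard plane, and $H^*(BR)=\F_2[w]$. Changing the notation of Section 5, put
\[
 B_a=H^*_R(\Lm^a,M),\qquad\cH_a=H^*_G(\Lm^a,M)\qquad(0<a\le\infty).
\]
As $G/R$ is the unit circle of the standard plane, the sequence \eqref{gysin} holds
with $U$ in place of $u$. Ranks and torsion refer to the ring $\F_2[U]$. Let
$\cT_a\subset B_a$ be the image of the torsion submodule of $\cH_\infty$, and let $e$
be the class of Lemma 2.3.

\medskip
{\bf Lemma 6.1.} {\it We have $w^3B_a=0$ for $0<a\le\infty$. Consequently}
\begin{equation}\label{wbound}
 \dim B_a^j\le\sum_{i=0}^2\dim H^{j-i}(\Lm^a),\qquad
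 \dim H^j_R(\Lm,\Lm^a)\le\sum_{i=0}^5\dim H^{j-i}(\Lm,\Lm^a).
\end{equation}

{\bf Proof.} Let $R$ act on $Y=\Lm^a\times[0,\frac12]$ through the first factor, and
on $M\times M$ by exchanging the factors. The map $f(\ga,s)=(\ga(s),\ga(-s))$ is
equivariant. Let $\ka$ be the pull-back by $f$ of the equivariant Thom class of the
diagonal. Both ends of $Y$ are mapped into the diagonal. Its normal bundle is the
trivial bundle $TS^3$ with $r$ acting by $-1$, so $\ka$ restricts to $w^3$ on each
end.

Let $W\subset Y$ be the set where ${\rm dist}(\ga(s),\ga(-s))<\delta$. Define
$A:W\to\Lm^a$ by replacing $\ga|_{[-s,s]}$ with the minimizing geodesic. This map is
continuous and equivariant. It is the identity at $s=0$ and has values in $M$ at
$s=\frac12$. For $\eta\in H^R_*(\Lm^a)$, the copies of $\eta$ in the two ends are
homologous in $Y$. Apply $A_*(\ka\cap\cdot)$, using the cap product of Section 3 on
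Borel constructions. We find that $w^3\cap\eta$ lies in the image of $H^R_*(M)$.
Since $\ev$ is an equivariant retraction onto $M$, the map
$H^R_*(\Lm^a)\to H^R_*(\Lm^a,M)$ is onto. So $w^3$ annihilates $H^R_*(\Lm^a,M)$, and
by duality $B_a$.

By the exact sequence of the triple $(\Lm,\Lm^a,M)$, $w^6$ annihilates
$H^*_R(\Lm,\Lm^a)$. For any $R$-pair, $H^j_R/wH^{j-1}_R$ embeds in $H^j$. Finally,
$H^*(\Lm^a,M)$ is a summand of $H^*(\Lm^a)$. This gives \eqref{wbound}. \hb

{\bf Lemma 6.2.} {\it We have $B_\infty={\rm im}(\cH_\infty\to B_\infty)+e\cT_\infty$,
and $\cT_\infty^j\ne0$ for every positive $j\equiv2$ mod $8$.}

\medskip
{\bf Proof.} The assertion does not involve $F$. Regard $S^3$ as the unit
quaternions. Left multiplication on $\Lm$ is free and commutes with $G$. So
$\varpi:\Lm\to Q=S^3\backslash\Lm$ is the sphere bundle of a $G$-vector bundle of
rank $4$, with Euler class $\chi\in H^4_G(Q)$. The loops with $\ga(0)=1$ form an
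$R$-equivariant section. Hence $\chi$ vanishes in $H^*_R(Q)$, and $\chi=U\chi'$ for
some $\chi'\in H^2_G(Q)$.

The round energy is a $G$-invariant Morse--Bott function on $Q\cong\Om S^3$. Its
critical manifolds are the point $Q_0=\varpi(M)$ and, for $k\in\N$, the $2$-sphere
$S_k$ of the loops $\exp(2\pi kt\zeta)$ with $\zeta$ an imaginary unit quaternion.
The index of $S_k$ is $4k-2$. On $S_k$ the circle acts trivially and $r$ acts
antipodally, so $H^*_G(S_k)=A:=\F_2[w,U]/(w^3)$. Let $Q_k$ be a sublevel set just
above $S_k$. By equivariant Morse theory (cf. \cite{Hin}), $H^*_G(Q_k,Q_{k-1})$ is a
free $A$-module on a Thom class $b_k$ of degree $4k-2$.

Since $H^j_G(Q,Q_k)=0$ for $j\le4k+1$, the map
$H^j_G(Q,Q_{k-1})\to H^j_G(Q_k,Q_{k-1})$ is bijective for $j\le4k$ and injective for
$j=4k+1$. So $b_k$ extends to $(Q,Q_{k-1})$, and there
\[
 w^3b_k=0,\qquad\chi'b_k=\chi'_kb_k ,
\]
where $\chi'_k\in A$ is the restriction of $\chi'$ to $S_k$. It follows that
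$H^*_G(Q,Q_0)=\bigoplus_kAb_k$, and that $\chi$ acts on $Ab_k$ as $U\chi'_k$.

If $k$ is even, the above section is $\Gamma$-equivariant over $S_k$. Restriction
from $G$ to $\Gamma$ is injective by the projective bundle theorem, since
$G/\Gamma=\R P^1$. Hence $U\chi'_k=0$. If $k$ is odd, $\tau$ acts antipodally on the
fibre over a point of $S_k$. So $U\chi'_k$ restricts non-trivially to
$\langle\tau\rangle$, on which $w$ vanishes. Hence $\chi'_k$ is $U$ or $U+w^2$, and
$U^3b_k=\chi\chi'_kb_k$.

As $H^*_G(Q,Q_0)$ is torsion free, $H^*_R(Q,Q_0)$ is its quotient by $U$, with the
basis $w^ib_k$, $0\le i\le2$. The map $(\ev,\varpi):\Lm\to S^3\times Q$ is an
$R$-equivariant homeomorphism. So $B_\infty$ has the basis $\varpi^*(w^ib_k)$,
$e\varpi^*(w^ib_k)$, and the classes of the first kind lift to $\cH_\infty$. Consider
the Gysin sequence
\[
 H^{*-4}_G(Q,Q_0)\xrightarrow{\chi}H^*_G(Q,Q_0)\xrightarrow{\varpi^*}\cH_\infty^*
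 \xrightarrow{\varpi_!}H^{*-3}_G(Q,Q_0)\xrightarrow{\chi}H^{*+1}_G(Q,Q_0).
\]
For odd $k$ it gives $U^3\varpi^*b_k=0$, so $\varpi^*(w^ib_k)\in\cT_\infty$. For even
$k$ it gives a class in $\cH_\infty$ which $\varpi_!$ maps to $w^ib_k$. The image of
this class in $B_\infty$ is $e\varpi^*(w^ib_k)$ modulo classes of the first kind.
Both assertions follow. \hb

{\bf Theorem 6.3.} {\it Assume (F). There are $0<s_0<s_1$ such that multiplication by
$e$ is injective on $\cT_a$ whenever $a\in(2^ms_0,2^ms_1)$ for some $m\in\N$.}

\medskip
{\bf Proof.} Let $I_a$ be the image of $B_\infty\to B_a$, and put
$T(a)=\dim B_a/I_a$. In degree $j$ this quotient embeds in $H^{j+1}_R(\Lm,\Lm^a)$. By
\eqref{wbound} and Theorem 4.1 (ii), $B_a$ is finite dimensional and $T$ is bounded.

Let $v\in H^1(B\Gamma)$ be the character with kernel $R$. Then $U=v(v+w)$, and
$H^*_\Gamma=H^*_G\oplus vH^*_G$ for $G$-pairs, by the projective bundle theorem. The
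class $U$ vanishes on every subgroup of $\Gamma$ not containing $\tau$. The fixed set
of $\tau$ in $\Lm^{2a}$ is $R$-homeomorphic to $\Lm^a$. By Lemma 2.1 and the
localization theorem (Section III.3 of \cite{tD}), the restriction
\[
 \cH_{2a}\oplus v\cH_{2a}=H^*_\Gamma(\Lm^{2a},M)\to B_a\otimes\F_2[v]
\]
has torsion kernel and cokernel. The target is free of rank $2\dim B_a$, since $U$ is
monic of degree $2$ in $v$. Hence $\rank\cH_{2a}=\dim B_a$. If $H'$ is the image of
$\cH_\infty\to\cH_{2a}$, then $H'\oplus vH'$ is mapped into $I_a\otimes\F_2[v]$, and
in the same way $\rank H'\le\dim I_a$.

Put $t=t(\cH_{2a})$. From \eqref{alg1}--\eqref{gysin} and Lemma 6.2 we get
\[
 \dim B_{2a}=\dim B_a+2t,\qquad\dim I_{2a}\le\dim I_a+t+\dim e\cT_{2a},\qquad
 \dim\cT_{2a}\le t .
\]
Therefore
\[
 T(2a)\ge T(a)+\dim\cT_{2a}-\dim e\cT_{2a}.
\]
As in Corollary 5.3, take for $(s_0,s_1)$ an interval on which $T$ is maximal. \hb

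\section{Proofs of Theorems 1.1 and 1.2}

{\bf Proof of Theorem 1.1.} If $\dim M=2$, then $M=S^2$, and every reversible Finsler
$2$-sphere has infinitely many closed geodesics by \cite{DMMS}. So let
$n=\dim M\ge3$, and assume (F).

\medskip
{\bf Case 1.} $n\ge4$.

\medskip
By Theorems A and B, $M$ satisfies \eqref{mono}. By Theorem 4.1 with $\K=\Q$, some
frequency is positive. Let $\alpha_*$ be the least positive frequency, and put
\[
 l=(6n+D+3)/\alpha_* .
\]
Choose an odd prime $p$ as in Lemma 2.5, so large that $p\ell_i>(q+1)(l+1)$ for all
$i$, and take $\K=\F_p$. The number $\alpha$ belonging to this field is a positive
frequency by Theorem 4.1. Thus $\alpha\ge\alpha_*$, whichever $p$ was chosen.

An interval of length $(q+1)(l+1)$ contains at most $q$ points of $p\Sigma$. So it
contains a closed subinterval of length $l$ which misses $p\Sigma$. By Corollary 5.3
there are therefore intervals $[a_0,a_1]$, with $a_1-a_0=l$ and $a_0$ arbitrarily
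large, which satisfy the hypotheses of Theorem 5.4. Since $\alpha l\ge6n+D+3$, there
is $j\in j_0+D\N$ with
\[
 \alpha a_0+3n+1<j<\alpha a_1-3n-1 .
\]
As $D$ is even, $j\equiv d-1$ mod $2$.

Apply Theorem 4.1 (i) with $K=\alpha l$. For large $a_0$ it gives
\[
 H^{j-1}(\Lm^{a_0})=H^j(\Lm^{a_0})=0,\qquad
 H^i(\Lm,\Lm^{a_1})=0\quad(j-1\le i\le j+1).
\]
Hence $\psi_j(a_0)=0$, while by Lemma 2.5 (ii)
\[
 \psi_j(a_1)=\sg H^j(\Lm)-\sg H^{j-1}(\Lm)\ne0 .
\]
This contradicts Theorem 5.4.

\medskip
{\bf Case 2.} $n=3$.

\medskip
By Perelman's theorem (see \cite{MoT}), $M$ is diffeomorphic to $S^3$. We take
$\K=\F_2$ and use the notation of Section 6. Choose $[a_0,a_1]$ inside one of the
intervals of Theorem 6.3, with $a_1-a_0=30/\alpha$ and $a_0$ large. Choose
$j\equiv2$ mod $8$ with $\alpha a_0+11<j<\alpha a_1-9$. By Theorem 4.1 (i) and
\eqref{wbound},
\[
 B_{a_0}^j=0,\qquad H^j_R(\Lm,\Lm^{a_1})=0 .
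\]
Lemma 6.2 provides a class $0\ne\beta\in\cT_\infty^j$. Its restriction $\beta_a$ to
$B_a$ is zero for $a=a_0$ and non-zero for $a=a_1$. So there is
$t\in\Sigma\cap[a_0,a_1)$ with $\beta_t=0$ and $\beta_{t+\ep}\ne0$ for small $\ep>0$.
Then $\beta_{t+\ep}$ comes from $H^j_R(\Lm^{t+\ep},\Lm^t)$, and Lemma 2.3 (ii) gives
$e\beta_{t+\ep}=0$. Since $\beta_{t+\ep}\in\cT_{t+\ep}$, this contradicts
Theorem 6.3.

Thus (F) is impossible in both cases. \hb

{\bf Proof of Theorem 1.2.} Lift $F$ to the universal cover $\tilde M$, which is
compact. Every closed geodesic of $\tilde M$ runs along a lift of a prime closed
geodesic of $M$, and each geodesic $\R\to M$ has only ${}^{\#}\pi_1(M)$ lifts. So the
natural map ${\rm CG}(\tilde M,F)\to{\rm CG}(M,F)$ has finite fibres. Its domain is
infinite by Theorem 1.1, and hence so is its target. \hb

\end{document}
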